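\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rge}{rge}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\Add}{Add}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}[thm]
\newtheorem{assumpt}[thm]{Assumption}
\newtheorem{coll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Where GCH can hold on a closed set of singular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the patterns that GCH can have along a closed sequence of singular cardinals in a cardinal-preserving extension of a model of GCH.
Besides Silver's theorem there is exactly one restriction: below a singular cardinal of uncountable cofinality, GCH holds on a club or fails on a club.
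The restriction comes from a ZFC theorem on traces of families of sets, and every remaining pattern is realized on a closed set of former regulars.
\end{abstract}

\maketitle

\section{introduction}

Gitik and Jirattikansakul \cite{GJ1} introduced a Radin forcing with no top measure, which adds a club of former regulars to an inaccessible cardinal and preserves all cardinals.
In \cite{GJ2} they used it to make the power function behave differently on different stationary subsets of such a club, continuing the work of Gitik and Merimovich \cite{GM}.
These results belong to the search for an analogue of Easton's theorem at singular cardinals.
By Silver's theorem \cite{Silver}, the behavior along a closed set is not arbitrary.
Gitik asked whether GCH can hold on a stationary and co-stationary subset of a \emph{singular} cardinal of uncountable cofinality (see \cite{GSS}).
Gitik, Schindler and Shelah \cite{GSS} showed that a certain pcf principle rules this out, and that the failure of their principle implies projective determinacy.
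Their theorem gives no information once large cardinals are available.

We show that in Easton's setting, where one starts from GCH and preserves cardinals, the answer is negative, whatever large cardinals and whatever forcing are used.
We also show that this law and Silver's theorem are the only restrictions.
Our main result is the following.

\begin{thm}
\label{mainthm}
Assume GCH.
Let $\delta$ be an ordinal below a supercompact cardinal, and let $S$ be a set of limit ordinals $\leq\delta$.
The following are equivalent.
\begin{enumerate}
\item Some cardinal-preserving forcing which adds no subsets of $\delta$ forces that there is an increasing continuous sequence $\langle\kappa_\alpha\mid\alpha\leq\delta\rangle$ of strong limit cardinals above $\delta$ such that for limit $\alpha\leq\delta$,
\[2^{\kappa_\alpha}=\kappa_\alpha^+\iff\alpha\in S.\]
\item For every $\alpha\leq\delta$ of uncountable cofinality, either $S\cap\alpha$ is nonstationary in $\alpha$, or $S\cap\alpha$ contains a club in $\alpha$ and $\alpha\in S$.
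\end{enumerate}
Furthermore, when (2) holds the forcing can be chosen so that every $\kappa_\alpha$ is inaccessible in the ground model, and every regular cardinal which is not a limit point of the sequence remains regular.
\end{thm}

The implication from (1) to (2) uses no large cardinals, and it needs only one successor cardinal at a time to be preserved.

\begin{thm}
\label{zeroone}
Let $V\subseteq W$ be transitive models of ZFC with the same ordinals, and suppose that $V$ satisfies GCH.
Let $\lambda$ be a singular cardinal of uncountable cofinality in $W$ with $(\lambda^+)^V=(\lambda^+)^W$.
Then in $W$, the set $\{\mu<\lambda\mid 2^\mu=\mu^+\}$ either contains a club or is nonstationary.
\end{thm}

This follows from a theorem of ZFC.
For $\mathcal F\subseteq\mathcal P(\lambda)$ and $\mu<\lambda$, write $\mathcal F\restriction\mu=\{A\cap\mu\mid A\in\mathcal F\}$.

\begin{thm}
\label{traces}
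Let $\lambda$ be a singular cardinal of uncountable cofinality and $1\leq n<\omega$.
Suppose that $2^\mu\leq\mu^{+n}$ for stationarily many cardinals $\mu<\lambda$.
Then for every $\mathcal F\subseteq\mathcal P(\lambda)$ with $|\mathcal F|\geq\lambda^{+n}$, we have $|\mathcal F\restriction\mu|=2^\mu$ for club many $\mu<\lambda$.
\end{thm}

We note the limits of these results.
They do not answer Gitik's question in full, since they say nothing when $\lambda^+$ is collapsed.
Our construction realizes arbitrary successor gaps below the supercompact cardinal (Theorem \ref{realize}), but we prove the converse only for the distinction between GCH and its failure.
We have not tried to optimize the large cardinal assumption.

The closest earlier work is \cite{GSS}, and the step of passing to a limit point of a stationary set given by Fodor's lemma already appears there.
Our proof of Theorem \ref{traces} uses neither pcf theory nor core models.
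It combines that step with the counting in the Baumgartner--Prikry proof of Silver's theorem \cite{BP} and with Kuratowski's free set theorem \cite{Kur}.
Effects of Silver's type for pairs of models are also studied in \cite{GitikSilver}.
The forcing for Theorem \ref{mainthm} can be thought of as a Magidor forcing with shorter patterns inserted between consecutive points of its club, in the spirit of \cite{GJ1}.
We obtain it from an iterated ultrapower, following the idea of Bukovsk\'y and Dehornoy \cite{Buk77,Deh} (see also \cite{Hayut}), so that no Prikry property has to be proved.

The paper is organized as follows.

\begin{itemize}
\item Section \ref{basicfacts} fixes the assumption and collects the known facts that we use.
\item Section \ref{preparation} prepares a model with many measures of each required kind.
\item Section \ref{iteration} builds an iterated ultrapower which follows a given pattern.
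\item Section \ref{cardinalbehave} shows that adding the critical points to the final iterate changes neither the cardinals nor the power function.
\item Section \ref{mainforcing} derives the forcing for Theorem \ref{mainthm}.
\item Section \ref{optimal} proves Theorems \ref{traces} and \ref{zeroone}, and completes the proof of Theorem \ref{mainthm}. It can be read independently of the construction.
\end{itemize}

We assume familiarity with iterated ultrapowers and reverse Easton iterations, as in \cite{Jech} and \cite{Cummings}.

\section{Basic facts}
\label{basicfacts}

\begin{defn}
An ordinal-valued function $f$ on the limit ordinals $\leq\delta$ is \emph{admissible} if for every $\alpha\leq\delta$ of uncountable cofinality, $f$ is constant on some club in $\alpha$, and the constant value is at least $f(\alpha)$.
\end{defn}

The following is in force from Section \ref{preparation} to Section \ref{mainforcing}.

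\begin{assumpt}
\label{assumption}
The ground model $V_0$ satisfies GCH, $\kappa$ is supercompact, $\nu<\kappa$ is an infinite cardinal, $\delta<\nu$, and $f$ is an admissible function on the limit ordinals $\leq\delta$ with values below $\nu$.
\end{assumpt}

\textbf{Notations and conventions}:
Limit ordinals are nonzero, and inaccessible means strongly inaccessible.
Until Section \ref{optimal}, the letters $m$ and $n$ range over ordinals below $\nu$.
For normal measures on the same cardinal, $U\lhd U'$ means that $U\in\Ult(V,U')$.
Inner models satisfy ZFC.
If $M$ is an inner model and $A$ is a set of ordinals, then $M[A]$ is the least inner model which includes $M$ and contains $A$.
It satisfies ZFC in the language with a predicate for $M$.
We identify an increasing sequence of ordinals with its range.

The first fact is Bukovsk\'y's theorem \cite{Buk73}; see also \cite{FFS}.

\begin{prop}
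\label{bukovsky}
Let $M$ be an inner model of $N$, and let $\lambda$ be an infinite cardinal of $M$.
Suppose that for every ordinal $\eta$ and every $h:\eta\to\mathrm{On}$ in $N$, there is a function $H\in M$ on $\eta$ such that $h(\zeta)\in H(\zeta)$ and $|H(\zeta)|^M\leq\lambda$ for all $\zeta<\eta$.
Then $N$ is a generic extension of $M$ by a forcing which is $\lambda^+$-c.c.\ in $M$.
\end{prop}

The next two facts are standard; see \cite[Chapter 15]{Jech} and \cite[Section 8]{Cummings}.

\begin{prop}
\label{generated}
Let $A\subseteq\lambda$, and suppose that $M[A]$ is a $\lambda^+$-c.c.\ generic extension of $M$.
Then in $M$ there is a complete Boolean algebra $\mathbb B$ of size at most $2^\lambda$, which is $\lambda^+$-c.c.\ and completely generated by a sequence $\langle b_\xi\mid\xi<\lambda\rangle$, and there is an $M$-generic $G\subseteq\mathbb B$ with $A=\{\xi\mid b_\xi\in G\}$.
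For every inner model $Q\subseteq M$ which contains $\mathbb B$, $\mathcal P(\mathbb B)^M$ and the sequence of generators, $Q[A]=Q[G]$.
\end{prop}

When $\mathbb B$ is completely generated by the $b_\xi$, $G$ is generic and $A=\{\xi\mid b_\xi\in G\}$, we say that $(\mathbb B,G)$ is \emph{generated by $A$}.

\begin{prop}
\label{closure}
Let $Q$ be an inner model of $M$ which is closed under $\lambda$-sequences in $M$.
If $P\in Q$ is $\lambda^+$-c.c.\ in $M$ and $G\subseteq P$ is $M$-generic, then $Q[G]$ is closed under $\lambda$-sequences in $M[G]$.
\end{prop}

The last fact is proved by a well-known argument of Solovay.

\begin{prop}
\label{solovay}
Let $i:V\to N$ have critical point $\kappa$, where $N$ is closed under $2^\kappa$-sequences.
Let $A\subseteq\kappa$ with $\kappa\in i(A)$.
Then for every $\nu<\kappa$ there is a $\lhd$-increasing sequence of length $\nu$ of normal measures on $\kappa$ which contain $A$.
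\end{prop}

\begin{proof}
Call $Y\subseteq\mathcal P(\kappa)$ \emph{bad} if there is no normal measure $U$ with $A\in U$ and $Y\in\Ult(V,U)$.
Since $V_{\kappa+2}\subseteq N$, the models $V$ and $N$ have the same bad sets.
Let $U$ be the normal measure derived from $i$, and let $k:\Ult(V,U)\to N$ be the factor map.
Then $k$ fixes $\kappa$, $A$, and every subset of $\mathcal P(\kappa)$ in its domain.
If there is a bad set, then by elementarity some $Y$ is bad in $\Ult(V,U)$.
So $Y=k(Y)$ is bad in $N$, and hence in $V$.
This is impossible, as $A\in U$ and $Y\in\Ult(V,U)$.

Thus there is no bad set.
Fewer than $\kappa$ many measures are coded by one subset of $\mathcal P(\kappa)$, so the sequence can be chosen by recursion.
\end{proof}

\section{The preparation}
\label{preparation}

Work in $V_0$, and let $\theta=\kappa^{+\nu+1}$.
From a Laver function \cite{Laver} we obtain $\varphi:\kappa\to\nu$ such that for each $n<\nu$ there is a $\theta$-supercompactness embedding $j$ with critical point $\kappa$ and $j(\varphi)(\kappa)=n$.
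Let
\[A_n=\{\lambda\in(\nu,\kappa)\mid\lambda\text{ is inaccessible and }\varphi(\lambda)=n\}.\]
Let $P_\kappa$ be the Easton support iteration which forces with $\Add(\lambda,\lambda^{+\varphi(\lambda)+1})$ at each inaccessible $\lambda\in(\nu,\kappa)$.
Let $G$ be $P_\kappa$-generic and put $V=V_0[G]$.

By the usual analysis, $P_\kappa$ is $\kappa$-c.c., adds no subsets of $\nu$, and preserves cofinalities and inaccessibility.
For $\lambda\in A_n$ we have $2^\lambda=\lambda^{+n+1}$ in $V$, and the part of the iteration after stage $\lambda$ adds no sequences of length $2^\lambda$.

\begin{defn}
In $V$, a cardinal $\lambda$ has \emph{type $m$} if $\lambda\in A_m$ and for every $n\in[m,\nu)$ there is a $\lhd$-increasing sequence of length $\nu$ of normal measures on $\lambda$ which contain $A_n\cap\lambda$.
\end{defn}

\begin{prop}
\label{types}
In $V$, for every $m<\nu$ the cardinals of type $m$ are stationary in $\kappa$.
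\end{prop}

\begin{proof}
For inaccessible $\lambda\in(\nu,\kappa]$, let $\Psi(\lambda)$ be the following statement of $V_0$: whenever $m\leq n<\nu$, the forcing $P_\lambda*\Add(\lambda,\lambda^{+m+1})$ forces that there is a $\lhd$-increasing sequence of length $\nu$ of normal measures on $\lambda$ which contain $A_n\cap\lambda$.
We first prove $\Psi(\kappa)$.

Suppose that $m=n$, and let $g$ be $\Add(\kappa,\kappa^{+n+1})$-generic over $V$.
Take a $\theta$-supercompactness embedding $j$ of $V_0$ with $j(\varphi)(\kappa)=n$.
Then $j(P_\kappa)$ factors as $P_\kappa*\Add(\kappa,\kappa^{+n+1})*\dot R$, where $R$ is $\theta^+$-closed in $V[g]$.
By Silver's argument with the master condition $\bigcup j[g]$, the embedding $j$ lifts to $V[g]$ in a $\theta^+$-closed extension of $V[g]$.
The normal fine measure on $\mathcal P_\kappa(\kappa^{+n+1})$ derived from the lift has size $\kappa^{+n+2}<\theta$, so it belongs to $V[g]$.
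It concentrates on the sets $x$ with $x\cap\kappa\in A_n$.
Since $2^\kappa=\kappa^{+n+1}$ in $V[g]$, Proposition \ref{solovay} gives the sequence.

Suppose now that $m<n$, and put $\mu=\kappa^{+m+1}$.
In $V$ we have $\mu^\kappa=\mu$.
So for a large regular $\chi$ there is $X\prec H_\chi$ of size $\mu$, closed under $\kappa$-sequences, with $\mu\subseteq X$.
Let $\bar X$ be its transitive collapse, and let $\bar\mu$ be the collapse of $\kappa^{+n+1}$.
Then $|\bar\mu|=\mu$, and $\Add(\kappa,\bar\mu)$ is computed correctly in $\bar X$ and is isomorphic in $V$ to $\Add(\kappa,\mu)$.
Let $g$ be $V$-generic for it.
By elementarity and the first case, $\bar X[g]$ contains a sequence which it believes to be as required.
By the chain condition, $\bar X[g]$ and $V[g]$ have the same $V_{\kappa+1}$.
Being a normal measure on $\kappa$, and the relation $\lhd$, are expressed by quantifying over $V_{\kappa+1}$.
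So the sequence is as required in $V[g]$.
This proves $\Psi(\kappa)$.

Now fix $m$, and take a $\theta$-supercompactness embedding $j:V_0\to M$ with $j(\varphi)(\kappa)=m$.
The statement $\Psi(\kappa)$ depends only on $H_\theta$, so it holds in $M$.
Hence $\{\lambda\in A_m\mid\Psi(\lambda)\}$ is stationary in $V_0$, and by the $\kappa$-c.c.\ it is stationary in $V$.
For $\lambda$ in this set, the required measures exist right after stage $\lambda$, and the rest of the iteration does not affect them.
So $\lambda$ has type $m$.
\end{proof}

\begin{defn}
Work in $V$.
By recursion on $\rho\leq\delta+1$, call an inaccessible $\lambda\leq\kappa$ \emph{$\rho$-rich} if for all $\rho'<\rho$ and $m<\nu$, the $\rho'$-rich cardinals of type $m$ are unbounded in $\lambda$.
\end{defn}

A $\rho$-rich cardinal is $\rho'$-rich for every $\rho'<\rho$.

\begin{coll}
\label{rich}
$\kappa$ is $(\delta+1)$-rich.
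\end{coll}

\begin{proof}
We show by induction on $\rho\leq\delta$ that for each $m$ the $\rho$-rich cardinals of type $m$ are unbounded in $\kappa$.
By the induction hypothesis, there is a club in $\kappa$ all of whose inaccessible members are $\rho$-rich.
Now apply Proposition \ref{types}.
\end{proof}

\section{The iteration}
\label{iteration}

In this section and the next we work in $V$.

\begin{defn}
An \emph{iteration} consists of models $M_\alpha$ and commuting elementary embeddings $j_{\alpha,\beta}:M_\alpha\to M_\beta$ for $\alpha\leq\beta\leq\delta+1$, together with a sequence $\langle\kappa_\alpha,U_\alpha\mid\alpha\leq\delta\rangle$, such that
\begin{enumerate}
\item $M_0=V$, and direct limits are taken at limit stages.
\item $\vec\kappa=\langle\kappa_\alpha\mid\alpha\leq\delta\rangle$ is increasing and continuous, $\kappa_0>\nu$, and $\kappa_\alpha$ is inaccessible in $M_\alpha$.
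\item either $U_\alpha$ is a normal measure on $\kappa_\alpha$ in $M_\alpha$ and $j_{\alpha,\alpha+1}$ is its ultrapower map, or $U_\alpha=\emptyset$ and $j_{\alpha,\alpha+1}$ is the identity.
\end{enumerate}
The iteration is \emph{coherent} at a limit ordinal $\beta\leq\delta$ if either $U_\beta=\emptyset$, or there are $\gamma<\beta$ and a normal measure $Z$ of $M_\gamma$ on a cardinal $\lambda$, such that $U_\beta=j_{\gamma,\beta}(Z)$ and for all $\alpha\in[\gamma,\beta)$,
\[\kappa_\alpha\leq j_{\gamma,\alpha}(\lambda)\quad\text{and}\quad U_\alpha\in\Ult(M_\alpha,j_{\gamma,\alpha}(Z)).\]
\end{defn}

Linear iterations by normal measures are well-founded, so we take all the $M_\alpha$ to be transitive.
Types and richness in $M_\alpha$ are defined from the images of the sets $A_n$.

\begin{prop}
\label{existence}
There is an iteration such that for every limit $\beta\leq\delta$,
\begin{equation}
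\tag{$*_\beta$}
\text{it is coherent at $\beta$, and }M_{\beta+1}\models 2^{\kappa_\beta}=\kappa_\beta^{+f(\beta)+1}.
\end{equation}
\end{prop}

\begin{proof}
Let $\kappa_0\in(\nu,\kappa)$ be inaccessible and $U_0=\emptyset$.
By Corollary \ref{rich}, it is enough to prove the following claim and to apply it with $\gamma=0$, $\alpha=\delta$ and $\mu=\kappa$.

\begin{claim}
Let $\gamma<\alpha\leq\delta$.
Suppose that the iteration is defined up to $M_{\gamma+1}$, and that $\mu>\kappa_\gamma$ is $(\alpha+1)$-rich in $M_{\gamma+1}$.
Then the iteration can be continued up to $M_{\alpha+1}$ so that $U_\alpha=\emptyset$, $\kappa_\beta<j_{\gamma+1,\beta}(\mu)$ for all $\beta\in(\gamma,\alpha]$, and $(*_\beta)$ holds for all limit $\beta\in(\gamma,\alpha]$.
\end{claim}

We argue by induction on $\alpha$.
Suppose that $\alpha=\alpha'+1$.
If $\gamma<\alpha'$, first continue up to $M_\alpha$ by the induction hypothesis.
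In $M_\alpha$ the image of $\mu$ is a limit of inaccessibles and lies above $\kappa_{\alpha'}$.
Choose an inaccessible $\kappa_\alpha$ between the two, and let $U_\alpha=\emptyset$.

Suppose that $\alpha$ is a limit, and let $m=f(\alpha)$.
We choose $n\geq m$ and an increasing continuous sequence $\langle c_i\mid i<\cf(\alpha)\rangle$ cofinal in $\alpha$, with $c_0>\gamma$, such that
\begin{itemize}
\item $c_i$ is a successor ordinal if $i$ is zero or a successor,
\item $f(c_i)=n$ if $i$ is a limit.
\end{itemize}
If $\cf(\alpha)=\omega$, take $n=m$ and a cofinal $\omega$-sequence of successor ordinals above $\gamma$.
Otherwise admissibility gives a club of limit ordinals above $\gamma$, of order type $\cf(\alpha)$, on which $f$ has a constant value $n\geq m$.
Add $1$ to each of its members which is not a limit point of it.

In $M_{\gamma+1}$ choose an $\alpha$-rich $\lambda\in(\kappa_\gamma,\mu)$ of type $m$.
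Choose there a $\lhd$-increasing sequence $\langle Z_i\mid i<\cf(\alpha)\rangle$ of normal measures on $\lambda$ which concentrate on the cardinals $\tau$ with $2^\tau=\tau^{+n+1}$.
Write $\lambda_\beta=j_{\gamma+1,\beta}(\lambda)$.
At the points $c_i$ we put
\[\kappa_{c_i}=\lambda_{c_i},\qquad U_{c_i}=j_{\gamma+1,c_i}(Z_i).\]
If the interval $(c_i,c_{i+1})$ is nonempty, we fill it by the induction hypothesis, applied with $c_i$, $c_{i+1}-1$ and $\lambda_{c_i+1}$ in place of $\gamma$, $\alpha$ and $\mu$.
This is possible because $\lambda_{c_i+1}>\kappa_{c_i}$ and $\lambda_{c_i+1}$ is $\alpha$-rich in $M_{c_i+1}$.
The interval $(\gamma,c_0)$ is filled in the same way, below $\lambda$.
For $\beta$ in any of these intervals we have $\kappa_\beta<\lambda_\beta$, so the sequence is increasing.
Finally put $\kappa_\alpha=\lambda_\alpha$ and $U_\alpha=\emptyset$.

It remains to consider $\beta=\alpha$, and $\beta=c_i$ for limit $i$.
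Every ordinal below $\lambda_\beta$ has the form $j_{c_k,\beta}(\eta)$ with $c_k<\beta$ and $\eta<\lambda_{c_k}=\kappa_{c_k}$, and so it equals $\eta$.
Hence the sequence is continuous at $\beta$.

For $\beta=\alpha$, the statement $(*_\beta)$ holds because $U_\alpha=\emptyset$ and $\lambda_\alpha$ has type $m$ in $M_\alpha=M_{\alpha+1}$.
For $\beta=c_i$, \L o\'s's theorem gives $2^{\kappa_\beta}=\kappa_\beta^{+n+1}$ in $M_{\beta+1}$.
Coherence at $c_i$ is witnessed by $\gamma+1$ and $Z_i$.
Indeed, for $\xi\in(\gamma,c_i)$, either $U_\xi$ is empty, or it is a measure on a cardinal below $\lambda_\xi$, or it is $j_{\gamma+1,\xi}(Z_k)$ with $k<i$.
In each case it belongs to $\Ult(M_\xi,j_{\gamma+1,\xi}(Z_i))$.
\end{proof}

\section{The cardinal behavior}
\label{cardinalbehave}

Fix an iteration as in Proposition \ref{existence}, and for $\alpha\leq\delta+1$ let
\[N_\alpha=M_\alpha[\vec\kappa\restriction\alpha].\]

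\begin{lemma}
\label{closed}
Each $N_\alpha$ is closed under $\nu$-sequences in $V$.
\end{lemma}

\begin{proof}
Since $N_\alpha$ satisfies choice, it is enough to consider a sequence $\langle x_\zeta\mid\zeta<\nu\rangle$ of ordinals.
Write $x_\zeta=j_{0,\alpha}(g_\zeta)(\{\kappa_\xi\mid\xi\in t_\zeta\})$ with $g_\zeta\in V$ and $t_\zeta\in[\alpha]^{<\omega}$.
The sequence $\langle j_{0,\alpha}(g_\zeta)\mid\zeta<\nu\rangle$ is $j_{0,\alpha}(\langle g_\zeta\mid\zeta<\nu\rangle)$, and $\langle t_\zeta\mid\zeta<\nu\rangle\in V_{\kappa_0}$.
Both belong to $M_\alpha$, and together with $\vec\kappa\restriction\alpha$ they determine the given sequence.
\end{proof}

\begin{prop}
\label{preserve}
For each $\alpha\leq\delta$ the following hold.
\begin{enumerate}
\item $N_{\alpha+1}=M_{\alpha+1}[G_\alpha]$, where $(\mathbb B_\alpha,G_\alpha)$ is generated by $\vec\kappa\restriction(\alpha+1)$ over $M_{\alpha+1}$, and $|\mathbb B_\alpha|\leq 2^{\kappa_\alpha}$ in $M_{\alpha+1}$.
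\item $M_{\alpha+1}$ and $N_{\alpha+1}$ have the same cardinals and the same power function.
\item every regular cardinal of $M_{\alpha+1}$, other than the $\kappa_\beta$ with $\beta\leq\alpha$ a limit, is regular in $N_{\alpha+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction.
The case $\alpha=0$ is trivial.

For the step from $\alpha$ to $\alpha+1$, note that $\kappa_{\alpha+1}$ is inaccessible in $M_{\alpha+1}$, so we may assume that $\mathbb B_\alpha$ has rank below $\kappa_{\alpha+1}$.
The models $M_{\alpha+2}\subseteq M_{\alpha+1}$ have the same $V_{\kappa_{\alpha+1}}$.
By Proposition \ref{generated}, $N_{\alpha+2}=M_{\alpha+2}[G_\alpha]$, and we keep the same algebra.
Below $\kappa_{\alpha+1}$, (2) and (3) follow from the induction hypothesis.
From $\kappa_{\alpha+1}$ on they hold because the forcing is small.

Let $\beta$ be a limit.
If $U_\beta=\emptyset$, put $\gamma=0$ and $Q_\alpha=M_\alpha$ for $\alpha\leq\beta$.
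Otherwise let $\gamma$ and $Z$ witness coherence at $\beta$, and put
\[Q_\alpha=\Ult(M_\alpha,j_{\gamma,\alpha}(Z))\qquad(\gamma\leq\alpha\leq\beta).\]
In both cases $Q_\beta=M_{\beta+1}$, so $N_{\beta+1}=Q_\beta[\vec\kappa\restriction\beta]$.
For $\alpha\in[\gamma,\beta)$, the model $Q_\alpha$ contains $U_\alpha$ and is closed under $\kappa_\alpha$-sequences in $M_\alpha$.
So when $U_\alpha\neq\emptyset$, the restriction of $j_{\alpha,\alpha+1}$ to $Q_\alpha$ is the ultrapower map of $Q_\alpha$ by $U_\alpha$, and its target is $Q_{\alpha+1}$.
It follows that $\langle Q_\alpha\mid\gamma\leq\alpha\leq\beta\rangle$ is the iteration of $Q_\gamma$ by the same measures, with the restrictions of the same maps.
In particular, for $\alpha\in[\gamma,\beta)$,
\begin{equation}
\label{representation}
Q_\beta=\{j_{\alpha,\beta}(g)(s)\mid g\in Q_\alpha\text{ is a function and }s\in\dom(j_{\alpha,\beta}(g))\cap[\kappa_\beta]^{<\omega}\}.
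\end{equation}

Let $I$ be the set of successor ordinals in $(\gamma,\beta)$.
For $\alpha\in I$ let $K_\alpha=Q_\alpha[\vec\kappa\restriction\alpha]$.
As $Q_\alpha$ and $M_\alpha$ have the same $V_{\kappa_\alpha}$, we have $K_\alpha=Q_\alpha[G_{\alpha-1}]$, an extension by a forcing of size less than $\kappa_\alpha$.
By Proposition \ref{closure} and Lemma \ref{closed}, $K_\alpha$ is closed under $\nu$-sequences in $V$.

\begin{claim}
\label{sandwich}
For $\alpha\in I$, the model $Q_\beta$ and the map $j_{\alpha,\beta}\restriction Q_\alpha$ are classes of $K_\alpha$.
Moreover $N_{\beta+1}\subseteq K_\alpha$, and $N_{\beta+1}$ and $N_\alpha$ have the same $V_{\kappa_\alpha}$.
\end{claim}

\begin{proof}
We show by induction on $\xi\in[\alpha,\beta]$ that $\langle U_\zeta\mid\alpha\leq\zeta<\xi\rangle\in K_\alpha$.
If this holds for $\xi$, then $K_\alpha$ can form the iteration of $Q_\alpha$ up to $Q_\xi$.
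So $Q_\xi\subseteq K_\alpha$, and if $\xi<\beta$ then $U_\xi\in K_\alpha$.
At limit $\xi$ we use the closure of $K_\alpha$.
This proves the first assertion.
By closure again $\vec\kappa\restriction\beta\in K_\alpha$, so $N_{\beta+1}\subseteq K_\alpha\subseteq N_\alpha$.

The models $Q_\beta$ and $M_\alpha$ have the same $V_{\kappa_\alpha}$, and $G_{\alpha-1}$ is computed from it and $\vec\kappa\restriction\alpha$.
Every member of $V_{\kappa_\alpha}^{N_\alpha}$ has a name in $V_{\kappa_\alpha}^{M_\alpha}$, and so it belongs to $N_{\beta+1}$.
\end{proof}

\begin{claim}
\label{covering}
$N_{\beta+1}$ is a generic extension of $Q_\beta$ by a forcing which is $\kappa_\beta^+$-c.c.\ in $Q_\beta$.
\end{claim}

\begin{proof}
We verify the hypothesis of Proposition \ref{bukovsky}.
For a set $Y\in Q_\beta$ of functions, let
\[Y^*=\{g(s)\mid g\in Y\text{ and }s\in\dom(g)\cap[\kappa_\beta]^{<\omega}\}.\]
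In $Q_\beta$, if $|Y|\leq\kappa_\beta$ then $|Y^*|\leq\kappa_\beta$.

Let $h:\eta\to\mathrm{On}$ belong to $N_{\beta+1}$.
By extending $h$ we may assume that $\eta=j_{\gamma,\beta}(\eta_\gamma)$ for some $\eta_\gamma$.
Write $\eta_\alpha=j_{\gamma,\alpha}(\eta_\gamma)$.

Fix $\alpha\in I$.
By Claim \ref{sandwich} and (\ref{representation}), in $K_\alpha$ we can choose functions $g_\xi\in Q_\alpha$ for $\xi<\eta_\alpha$, such that $h(j_{\alpha,\beta}(\xi))\in\{j_{\alpha,\beta}(g_\xi)\}^*$.
Since $K_\alpha=Q_\alpha[G_{\alpha-1}]$, there is a function $\Phi\in Q_\alpha$ on $\eta_\alpha$ such that each $\Phi(\xi)$ is a set of at most $|\mathbb B_{\alpha-1}|$ many functions, and $g_\xi\in\Phi(\xi)$.
The cardinal $|\mathbb B_{\alpha-1}|$ is below $\kappa_\alpha$, so it is fixed by $j_{\alpha,\beta}$.
Define $H_\alpha\in Q_\beta$ by
\[H_\alpha(\zeta)=\big(j_{\alpha,\beta}(\Phi)(\zeta)\big)^*\qquad(\zeta<\eta).\]
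Its values have size at most $\kappa_\beta$ in $Q_\beta$, and $h(\zeta)\in H_\alpha(\zeta)$ whenever $\zeta\in\eta\cap\rge(j_{\alpha,\beta})$.

The sequence $\langle H_\alpha\mid\alpha\in I\rangle$ need not belong to $Q_\beta$, so we cover it.
Let $\epsilon=\min(I)$.
For $\alpha\in I$ choose a function $p_\alpha\in Q_\epsilon$ with $H_\alpha\in\{j_{\epsilon,\beta}(p_\alpha)\}^*$.
By closure, $\langle p_\alpha\mid\alpha\in I\rangle\in K_\epsilon$.
So there is a set of functions $Y\in Q_\epsilon$, of size less than $\kappa_\epsilon$, which contains every $p_\alpha$.
Then $j_{\epsilon,\beta}(Y)^*$ has size at most $\kappa_\beta$ in $Q_\beta$ and contains every $H_\alpha$.

In $Q_\beta$, let $H(\zeta)$ be the union of the sets $H'(\zeta)$, where $H'\in j_{\epsilon,\beta}(Y)^*$ is a function on $\eta$ all of whose values have size at most $\kappa_\beta$.
Then $|H(\zeta)|\leq\kappa_\beta$.
Every $\zeta<\eta$ lies in the range of $j_{\alpha,\beta}$ for some $\alpha\in I$, and hence $h(\zeta)\in H(\zeta)$.
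\end{proof}

Since $\vec\kappa\restriction\beta$ is a subset of $\kappa_\beta$, Claim \ref{covering} and Proposition \ref{generated} give (1).

Below $\kappa_\beta$, (2) and (3) follow from Claim \ref{sandwich} and the induction hypothesis, because $M_{\beta+1}$ and $M_\alpha$ have the same $V_{\kappa_\alpha}$ for $\alpha\in I$.
In particular $\kappa_\beta$ remains a cardinal.
Above $\kappa_\beta$, cardinals and regularity are preserved by the chain condition.
Finally, for a cardinal $\mu\geq\kappa_\beta$, the number of nice $\mathbb B_\beta$-names for subsets of $\mu$ is at most $(2^{\kappa_\beta})^\mu=2^\mu$, computed in $M_{\beta+1}$.
So $2^\mu$ does not change.
\end{proof}

\section{The main forcing}
\label{mainforcing}

\begin{thm}
\label{realize}
Under Assumption \ref{assumption}, there is a cardinal-preserving forcing in $V_0$ which adds no subsets of $\nu$, and which adds an increasing continuous sequence $\langle\kappa_\alpha\mid\alpha\leq\delta\rangle$ of strong limit cardinals above $\nu$ such that
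\begin{enumerate}
\item $2^{\kappa_\alpha}=\kappa_\alpha^{+f(\alpha)+1}$ for every limit $\alpha\leq\delta$.
\item every $\kappa_\alpha$ is inaccessible in $V_0$.
\item every regular cardinal of $V_0$ which is not a limit point of the sequence remains regular.
\end{enumerate}
\end{thm}

\begin{proof}
Let $M=M_{\delta+1}$.
For $\alpha<\delta$ the models $M$ and $M_{\alpha+1}$ have the same $V_{\kappa_{\alpha+1}}$.
So in $M$ every $\kappa_\alpha$ is inaccessible, and $2^{\kappa_\alpha}=\kappa_\alpha^{+f(\alpha)+1}$ for limit $\alpha\leq\delta$.
The model $M[\vec\kappa]$ is included in $V$, so it has the same subsets of $\nu$ as $M$.
By Proposition \ref{preserve}, after restricting $\mathbb B_\delta$ to a condition, $M$ satisfies the following statement.

\begin{quote}
There is a forcing which preserves cardinals and the power function, adds no subsets of $\nu$, and adds an increasing continuous sequence of length $\delta+1$ of ground model inaccessibles above $\nu$ satisfying (1), such that every regular cardinal other than its limit points remains regular.
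\end{quote}

The parameters $\nu$, $\delta$ and $f$ are fixed by $j_{0,\delta+1}:V\to M$.
So the statement holds in $V$.
As $G$ was an arbitrary generic, there is a $P_\kappa$-name $\dot{\mathbb Q}$ for such a forcing.
Since $P_\kappa$ preserves cofinalities and adds no subsets of $\nu$, the forcing $P_\kappa*\dot{\mathbb Q}$ is as required.
The members of the sequence are strong limit cardinals because $\dot{\mathbb Q}$ preserves the power function.
\end{proof}

\begin{coll}
\label{sufficient}
In Theorem \ref{mainthm}, (2) implies (1) together with the final assertion.
\end{coll}

\begin{proof}
Let $f(\alpha)=0$ for $\alpha\in S$, and $f(\alpha)=1$ for the other limit $\alpha\leq\delta$.
Let $\cf(\alpha)>\omega$.
If $S\cap\alpha$ is nonstationary, then $f$ has the value $1\geq f(\alpha)$ on a club in $\alpha$.
Otherwise, by (2), $f$ has the value $0$ on a club in $\alpha$, and $f(\alpha)=0$.
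So $f$ is admissible and Theorem \ref{realize} applies.
\end{proof}

\section{The restrictions are necessary}
\label{optimal}

We now drop Assumption \ref{assumption}.
Given $F:[X]^k\to\mathcal P(X)$, a set $a\in[X]^{k+1}$ is \emph{free} for $F$ if $x\notin F(a\setminus\{x\})$ for all $x\in a$.
We use Kuratowski's theorem \cite{Kur} in the following form.

\begin{prop}
\label{kuratowski}
Let $\mu$ be an infinite cardinal and $k<\omega$.
Then $|X|\geq\mu^{+k+1}$ if and only if every $F:[X]^k\to[X]^{\leq\mu}$ has a free set of size $k+1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{traces}]
The hypothesis implies that $\lambda$ is a strong limit.
Let $\rho=\cf(\lambda)$, and fix an increasing continuous sequence $\langle\lambda_i\mid i<\rho\rangle$ of strong limit cardinals above $\rho$ which is cofinal in $\lambda$.
The set
\[E=\{i<\rho\mid i\text{ is a limit and }2^{\lambda_i}\leq\lambda_i^{+n}\}\]
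is stationary.
For $i\in E$, Proposition \ref{kuratowski} gives
\[F_i:[\mathcal P(\lambda_i)]^n\to[\mathcal P(\lambda_i)]^{\leq\lambda_i}\]
with no free set of size $n+1$.
We may assume that its values are nonempty, and we enumerate them as $F_i(b)=\{F_i(b,\xi)\mid\xi<\lambda_i\}$.

Let $a\in[\mathcal P(\lambda)]^n$ and $A\subseteq\lambda$.
Say that $A$ \emph{depends on} $a$ if for stationarily many $i\in E$ we have $|a\restriction\lambda_i|=n$ and $A\cap\lambda_i\in F_i(a\restriction\lambda_i)$.
In this case, by Fodor's lemma there are a stationary $D\subseteq E$, an index $l<\rho$ and a function $u:D\to\lambda_l$ such that
\begin{equation}
\label{code}
A\cap\lambda_i=F_i(a\restriction\lambda_i,u(i))\qquad\text{for all }i\in D.
\end{equation}
The set $A$ is determined by $a$ and $u$, and there are at most $\lambda$ such functions $u$.
So at most $\lambda$ sets depend on a given $a$.

\medskip
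\noindent\emph{Step 1: every $B\subseteq\lambda$ depends on some $a\in[\mathcal F]^n$.}

Let $\mathcal F'=\mathcal F\setminus\{B\}$.
For $b\in[\mathcal F']^{n-1}$, let $F(b)$ be the set of $A\in\mathcal F'$ which depend on $b\cup\{B\}$.
Then $|F(b)|\leq\lambda$ and $|\mathcal F'|\geq\lambda^{+n}$.
By Proposition \ref{kuratowski} there is $a\in[\mathcal F']^n$ which is free for $F$.

For all large $i\in E$, the $n+1$ members of $a\cup\{B\}$ have distinct traces on $\lambda_i$, and these traces do not form a free set for $F_i$.
The same member of $a\cup\{B\}$ witnesses this for stationarily many $i$, and so it depends on the other $n$ members.
It is not a member of $a$, since $a$ is free for $F$.
Hence $B$ depends on $a$.

\medskip
\noindent\emph{Step 2: the set $T$ of limit $k<\rho$ with $|\mathcal F\restriction\lambda_k|<2^{\lambda_k}$ is nonstationary.}

Suppose that $T$ is stationary.
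For $k\in T$, let $\mathcal C_k$ be the collection of all sets of the form
\[\bigcup_{i\in d}F_i(b\restriction\lambda_i,v(i)),\]
where $b\in[\mathcal F\restriction\lambda_k]^n$, $d\subseteq E\cap k$, $|b\restriction\lambda_i|=n$ for all $i\in d$, and $v:d\to\lambda_l$ for some $l<k$.
Since $\lambda_k$ is a strong limit above $\rho$, there are at most $\lambda_k$ such functions $v$.
Therefore
\[|\mathcal C_k|\leq|\mathcal F\restriction\lambda_k|+\lambda_k<2^{\lambda_k}.\]
Let $\langle\cdot,\cdot\rangle$ be G\"odel's pairing function, under which every infinite cardinal is closed.
For a set $C$ of ordinals write $(C)_k=\{\xi\mid\langle k,\xi\rangle\in C\}$.
For each $k\in T$ choose $B_k\subseteq\lambda_k$ such that
\[B_k\neq(C)_k\quad\text{for all }C\in\mathcal C_k.\]
Combine these sets into
\[B=\{\langle k,\xi\rangle\mid k\in T\text{ and }\xi\in B_k\}\subseteq\lambda.\]
Since $\rho<\lambda_k$, we have $(B\cap\lambda_k)_k=B_k$ for all $k\in T$.

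By Step 1, $B$ depends on some $a\in[\mathcal F]^n$.
Take $D$, $l$ and $u$ as in (\ref{code}) for $B$ and $a$.
As $T$ is stationary, some $k\in T$ above $l$ is a limit point of $D$.
Then
\[B\cap\lambda_k=\bigcup_{i\in D\cap k}F_i(a\restriction\lambda_i,u(i)).\]
So $b=a\restriction\lambda_k$ and $v=u\restriction k$ witness that $B\cap\lambda_k\in\mathcal C_k$.
This contradicts the choice of $B_k$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeroone}]
Work in $W$, and suppose that $2^\mu=\mu^+$ for stationarily many $\mu<\lambda$.
Let $\mathcal F=\mathcal P(\lambda)^V$.
Since $(\lambda^+)^V=\lambda^+$, we have $|\mathcal F|\geq\lambda^+$.
For every infinite cardinal $\mu<\lambda$, the set $\mathcal F\restriction\mu$ is $\mathcal P(\mu)^V$, and by GCH in $V$ its size is at most $\mu^+$.
By Theorem \ref{traces} with $n=1$, for club many $\mu<\lambda$ we have $2^\mu=|\mathcal F\restriction\mu|\leq\mu^+$.
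\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Corollary \ref{sufficient}, it remains to show that (1) implies (2).
Let $W$ be an extension as in (1), and let $\alpha\leq\delta$ have uncountable cofinality.
No subsets of $\delta$ are added, so the cofinality of $\alpha$ and the clubs in $\alpha$ are the same in both models.
In $W$, the cardinal $\kappa_\alpha$ is singular of cofinality $\cf(\alpha)$, and $\{\kappa_\beta\mid\beta<\alpha\}$ is a club in it.
Suppose that $S\cap\alpha$ is stationary.
Then GCH holds on a stationary subset of $\kappa_\alpha$.
By Theorem \ref{zeroone} it holds on a club, so $S\cap\alpha$ contains a club.
By Silver's theorem $2^{\kappa_\alpha}=\kappa_\alpha^+$, so $\alpha\in S$.
\end{proof}

We close with a consequence for an inaccessible cardinal, which is the setting of \cite{GM} and \cite{GJ2}.
There GCH can hold on a stationary and co-stationary set.
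By Theorem \ref{zeroone}, if cardinals are preserved then this set and its complement never reflect together at a singular cardinal.
It follows that the two behaviors cannot be separated by cofinality.

\begin{coll}
\label{fat}
Let $W$ be a cardinal-preserving extension of a model of GCH.
In $W$, let $\kappa$ be inaccessible and $E=\{\mu<\kappa\mid 2^\mu=\mu^+\}$.
Suppose that there are a club $C\subseteq\kappa$ and a regular $\tau<\kappa$ such that every member of $C$ of cofinality $\tau$ lies in $E$.
Then $E$ is fat: for every club $D\subseteq\kappa$, the set $D\cap E$ has closed subsets of arbitrarily large order type below $\kappa$.
\end{coll}

\begin{proof}
We may assume that $D\subseteq C$ and that $D$ consists of cardinals.
Let $\rho\in(\tau,\kappa)$ be regular, and let $\lambda$ be the supremum of the first $\rho$ members of $D$ above $\rho$.
Then $\lambda$ is singular of cofinality $\rho$, and $E\cap\lambda$ is stationary in $\lambda$.
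By Theorem \ref{zeroone}, $D\cap E$ contains a club in $\lambda$, whose order type is at least $\rho$.
\end{proof}

For example, no such $W$ has a club in an inaccessible cardinal on which GCH holds at all points of cofinality $\omega_1$ and fails at all points of cofinality $\omega$, although Silver's theorem does not exclude this.

\end{document}
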